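\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\zb}{\bar z}
\newcommand{\kb}{\bar\kappa}
\newcommand{\s}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
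\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Null}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Morse Index and Energy of Willmore Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{MR}, A.~Michelat and T.~Rivi\`ere studied the Morse index along sequences of Willmore immersions of bounded energy, and proposed to investigate the compactness properties that follow from a bound on the index. We show that for Willmore tori in $\R^3$ whose conformal class stays in a compact set, the index bounds the energy: the Morse index grows at least linearly with the energy $W$. Unless the torus is an inverted minimal surface, we also determine the index asymptotically. Up to an error $O(W/\sqrt{\log W})$, it equals the index of the second-order operator $\Delta_g+|\mathring A|^2$, and the nullity is $O(W/\sqrt{\log W})$. Nothing is assumed about symmetries, umbilic points or self-intersections.
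\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History and Background}

Consider an immersion $\Phi:\Sigma\to\R^3$ of a closed oriented surface, with induced metric $g$, second fundamental form $A$, trace-free part $\mathring A$ and mean curvature $H=\frac12\tr_gA$. Its Willmore energy is
\[
W(\Phi)=\int_\Sigma H^2\,d\mathrm{vol}_g ,
\]
and the critical points of $W$, called Willmore immersions, solve
\begin{equation}\label{EL}
\Delta_gH+|\mathring A|^2H=0 .
\end{equation}
The second derivative of $W$ on normal variations is given by an elliptic operator of order four. We denote its index and nullity by $\Ind_W(\Phi)$ and $\Nul_W(\Phi)$. We denote by $\Ind_S(\Phi)$ and $\Nul_S(\Phi)$ the index and nullity of the Schr\"odinger operator $-(\Delta_g+|\mathring A|^2)$ that appears in \eqref{EL}. All these numbers are M\"obius invariant.

Willmore spheres were classified by Bryant \cite{Bryant}: they are round, or are inversions of minimal surfaces with embedded planar ends. Tori are far more varied \cite{Pinkall,BB,Bohle}. The Clifford torus has the least energy among them, by Marques--Neves \cite{MN} in codimension one and Ni--Wang \cite{NW} in general.

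The compactness theory of Willmore surfaces starts from a bound on the energy. This is so for the quantization theorems of Bernard--Rivi\`ere \cite{BR} and Laurain--Rivi\`ere \cite{LR}, for the semi-continuity theorems of Michelat--Rivi\`ere \cite{MR} and Michelat \cite{Mbranched}, and for Martino's quantization theorem under an index bound \cite{Martino}. Among the open problems of \cite{MR} is that of compactness under a bound on the Morse index. The first question there is whether the index controls the energy.

For spheres it does. Following work of Michelat \cite{Mindex} and Hirsch--M\"ader-Baumdicker \cite{HM}, Hirsch--Kusner--M\"ader-Baumdicker \cite{HKM} showed that $\Ind_W=W/4\pi-3$ for every non-round Willmore sphere. These results rest on the underlying minimal surface. For tori, instability is known in special families (see \cite{KSS}), and Heller--Pedit \cite{HP} raised the problem of classifying the stable ones. To the best of our knowledge, no lower bound for $\Ind_W$ that grows with the energy was known for general Willmore tori, even in a fixed conformal class.

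\subsection{From the Morse Index to the Energy}

One would like to find a negative variation in each region where $\int|\mathring A|^2$ is large. This is impossible, since a piece of a minimal surface of $\R^3$ is stable for $W$ whatever its total curvature. Our argument is global instead.

\subsubsection{A Model Case}

On the universal cover of the Clifford torus, with its flat metric, the two operators are positive multiples of $(\Delta+2)(\Delta+4)$ and $-(\Delta+2)$ (Weiner \cite{Weiner}). The first is negative for frequencies in the annulus $2<|\xi|^2<4$, and the second for frequencies in the disc $|\xi|^2<2$. These sets are disjoint, so neither form dominates the other. However, they have the same area. We prove that this equality persists for every Willmore torus that is not an inverted minimal surface, and then make it quantitative.

\subsubsection{Step 1: Twisted and Relative Indices}

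For a unitary character $k$ of $\pi_1(\Sigma)$, let $N_W(k)$ and $N_S(k)$ be the indices of the two operators acting on complex functions with multiplier $k$. We realise both as relative indices of strongly indefinite second-order forms on the same bundle.

\subsubsection{Step 2: A Deformation Exchanging the Two Operators}

The conformal Gauss map defines flat connections $\nabla^\lambda$ on spinors. The tensor product of $\nabla^\lambda$ with the dual of $\nabla^{e^{i\theta}\lambda}$ yields a path of forms that exchanges the two forms of Step~1 as $\theta$ goes from $0$ to $\pi$. Its spectral flow can be read on the spectral curve. It has mean zero in $k$ because the spinors of $\R^{4,1}$ are quaternionic.

\subsubsection{Step 3: The Size of the Spectral Curve}

We bound the monodromy of $\nabla^\lambda$ by $\varepsilon$-regularity along well-chosen closed geodesics. We deduce that the genus of the spectral curve and the length of its unitary part are $O(W/\sqrt{\log W})$.

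\subsubsection{Step 4: Removing the Twist}

These two quantities control the nullity and the oscillation of $N_W$ and $N_S$. Finally, Korevaar's eigenvalue estimate \cite{Korevaar} bounds $\Ind_S$ from below.

\subsection{Main Results}

\begin{main}\label{A}
There is a universal constant $c>0$ with the following property. For every compact subset $K$ of the moduli space of tori, there is $C_K<\infty$ such that every Willmore immersion $\Phi:T^2\to\R^3$ with conformal class in $K$ satisfies
\[
\Ind_W(\Phi)\geq c\,W(\Phi)-C_K .
\]
\end{main}

\begin{cor}
Let $\{\Phi_j\}$ be a sequence of Willmore tori in $\R^3$ with bounded Morse index and conformal classes in a compact set. Then $\sup_jW(\Phi_j)<\infty$. In particular, the bubble-tree compactness and the energy identity of \cite{BR} hold along a subsequence.
\end{cor}

Thus stable Willmore tori can have large energy only near the boundary of the moduli space. Theorem~\ref{A} comes from a more precise statement. Recall that Bryant's holomorphic quartic form vanishes on a Willmore torus exactly when the torus is a M\"obius image of a complete minimal surface in $\R^3$ with embedded planar ends \cite{Bryant}.

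\begin{main}\label{B}
Let $\Phi:T^2\to\R^3$ be a Willmore immersion with non-zero quartic form and conformal class in a compact set $K$. Then
\[
\big|\Ind_W(\Phi)-\Ind_S(\Phi)\big|+\Nul_W(\Phi)+\Nul_S(\Phi)\leq C_K\frac{W(\Phi)}{\sqrt{\log W(\Phi)}} .
\]
In particular, $\Ind_W/\Ind_S\to1$ and $\Nul_W/\Ind_W\to0$ along any sequence of such tori whose energy tends to infinity.
\end{main}

The identity behind these results is exact and holds in every conformal class.

\begin{main}\label{C}
For every Willmore torus in $\R^3$ with non-zero quartic form,
\[
\int N_W(k)\,dk=\int N_S(k)\,dk ,
\]
where $dk$ is the Haar probability measure on the unitary characters of $\pi_1(T^2)$.
\end{main}

\begin{rem}
The linear rate in Theorem~\ref{A} is optimal. The covering $\C/n\Gamma$ of a fixed Willmore torus $\C/\Gamma$ has the same conformal class, energy $n^2W$, and index at most $n^2\max N_W$.
\end{rem}

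\subsection{Open Problems and Future Work}

We do not prove that $C_K$ in Theorem~\ref{A} can be chosen independently of $K$. For thin tori, the oscillation of $N_W$ may be as large as its mean, and another argument would be needed. We also do not treat higher genus or higher codimension. The proof uses both the commutativity of the fundamental group and the spinors of $\R^{4,1}$. It is natural to ask whether the genus and the Morse index always bound the energy of a Willmore surface in $\R^3$. They are independent data, since the Lawson surfaces $\xi_{g,1}$ are all stable (Kusner--Wang \cite{KW}; see also \cite{HH}).

\subsection{Index Estimates in Geometric Analysis: History and Perspectives}

For complete minimal surfaces in $\R^3$, finite index is equivalent to finite total curvature (Fischer-Colbrie \cite{FC}). Lower bounds for the index in terms of the total curvature and the genus were given by Grigor'yan--Netrusov--Yau \cite{GNY}. Theorem~\ref{A} is a counterpart of these results for a fourth-order problem.

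We use the conformal frame of Burstall--Pedit--Pinkall \cite{BPP}. The conformal Gauss map was applied to the second variation of $W$ by Palmer \cite{Palmer} and by Martino \cite{Martino}. The family of flat connections is the usual one for harmonic maps \cite{Uhlenbeck}. Its reduction to constant coefficients and the residue formula for the energy follow ideas of Hitchin \cite{Hitchin}. The spectral curve of a Willmore torus, and the finiteness of its genus, are due to Schmidt \cite{Schmidt} and Bohle \cite{Bohle}; we reprove what we need. The operator $R$ of Section~\ref{sec:jacobi} is a twisted form of the recursion of Pinkall--Sterling \cite{PS}, and a link between nullity and spectral genus appears in \cite{HP}. The new ingredients are the deformation of Step~2 and the estimates of Steps~3 and~4.

\section{The Second Derivative of the Willmore Energy}

\subsection{The Conformal Frame}

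Let $\Sigma=\C/\Gamma$ have area $1$. Integrals over $\Sigma$ are taken with respect to Lebesgue measure. Let $\Phi:\Sigma\to\R^3$ be a conformal Willmore immersion with metric $e^{2\omega}|dz|^2$, unit normal $n$ and energy $W\geq4\pi$. The Minkowski product on $\R^{4,1}$ and its complex bilinear extension are written $\s{\cdot}{\cdot}$. Set
\[
\hat\Phi=\Big(\Phi,\tfrac{|\Phi|^2-1}2,\tfrac{|\Phi|^2+1}2\Big),\quad \hat n=(n,n\cdot\Phi,n\cdot\Phi),\quad X=e^{-\omega}\hat\Phi,\quad Y=\hat n+H\hat\Phi .
\]
The map $Y$ is the conformal Gauss map. It satisfies $\s YY=1$, and $\s{X_z}{X_{\zb}}=\frac12$. Let $Z$ be the null vector orthogonal to $Y,X_z,X_{\zb}$ with $\s XZ=-1$. By \cite{BPP}, there are complex functions $s,\kappa$ on $\Sigma$ such that
\begin{equation}\label{frame}
\begin{aligned}
X_{zz}&=-\tfrac s2X+\kappa Y,& X_{z\zb}&=-|\kappa|^2X+\tfrac12Z,\\
Z_z&=-2|\kappa|^2X_z-sX_{\zb}+2\kappa_{\zb}Y,\qquad& Y_z&=2\kappa_{\zb}X-2\kappa X_{\zb}.
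\end{aligned}
\end{equation}
The Gauss equation, and the Codazzi and Willmore equations taken together, read
\begin{equation}\label{GC}
s_{\zb}=6\kappa\kb_z+2\kappa_z\kb,\qquad \kappa_{\zb\zb}+\tfrac{\bar s}2\kappa=0 .
\end{equation}
Put $V=\s{Y_z}{Y_{\zb}}=2|\kappa|^2=\frac14e^{2\omega}|\mathring A|^2$. Then
\[
\s{Y_z}{Y_z}=0,\qquad Y_{z\zb}=-VY,\qquad W=2\int V .
\]
The operator $\cS=-\partial_z\partial_{\zb}-V$ has index $\Ind_S$ and nullity $\Nul_S$. The quartic form is $q\,dz^4$, where
\[
q=\s{Y_{zz}}{Y_{zz}}=-\s{Y_z}{Y_{zzz}}
\]
is holomorphic, hence constant. \emph{Until Section~\ref{sec:general} we assume $q\neq0$.} Then $Y_z$ vanishes nowhere. So $\kappa$ and $\kappa_{\zb}$ have no common zero, and $V>0$ almost everywhere.

Let $E=Y^\perp\otimes\C$, with the connection $\nabla w=dw+\s w{dY}Y$. Define
\begin{equation}\label{LSW}
L_Sw=-\nabla_z\nabla_{\zb}w-\s w{Y_z}Y_{\zb},\qquad
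L_Ww=-\nabla_z\nabla_{\zb}w+\s w{Y_{\zb}}Y_z-Vw .
\end{equation}
Note that $L_Ww$ is the projection to $E$ of $-w_{z\zb}-Vw$. Thus $L_W$ is the Jacobi operator of the harmonic map $Y$.

\subsection{Formula for Normal Variations}

For a complex function $u$, set
\begin{gather*}
Du=u_{zz}+\tfrac s2u,\quad \bar Du=u_{\zb\zb}+\tfrac{\bar s}2u,\quad Bu=\kappa_{\zb}u-\kappa u_{\zb},\quad \bar Bu=\kb_zu-\kb u_z,\\
\ell u=uZ-2u_{\zb}X_z-2u_zX_{\zb}+(2u_{z\zb}+Vu)X .
\end{gather*}
Differentiating with \eqref{frame} and the first equation of \eqref{GC} gives
\begin{equation}\label{dl}
\begin{aligned}
(\ell u)_z&=-2(Du)X_{\zb}+2(Bu)Y+\big(2(Du)_{\zb}-4\kappa\bar Bu\big)X,\\
(\ell u)_{\zb}&=-2(\bar Du)X_z+2(\bar Bu)Y+\big(2(\bar Du)_z-4\kb Bu\big)X .
\end{aligned}
\end{equation}

\begin{prop}\label{second}
There is a real symmetric differential operator $\cL$ of order four such that
\begin{equation}\label{defL}
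L_W(\ell u+2VuX)-(2\kb uY_z)_z-(2\kappa uY_{\zb})_{\zb}=-(\cL u)X .
\end{equation}
For real $u$, the second derivative of $W$ in the direction $e^\omega u\,n$ equals $4\int u\,\cL u$.
\end{prop}

\begin{proof}
By \eqref{dl}, $(\ell u)_{z\zb}\equiv2(Bu)Y_{\zb}+2(\bar Bu)Y_z$ modulo $X$ and $Y$. Therefore, modulo $X$,
\begin{gather*}
L_W(\ell u)\equiv-V\ell u-2(Bu)Y_{\zb}-2(\bar Bu)Y_z,\qquad
L_W(\varphi X)\equiv-\varphi_{\zb}X_z-\varphi_zX_{\zb}-\tfrac12\varphi Z,\\
Y_{zz}\equiv2\kappa_{\zb}X_z-2\kappa_zX_{\zb}-\kappa Z .
\end{gather*}
The coefficient of $Z$ on the left of \eqref{defL} is $-Vu-Vu+Vu+Vu=0$. The coefficient of $X_z$ is
\[
4|\kappa|^2u_{\zb}+4\kb Bu-4(|\kappa|^2u)_{\zb}-4\kb\kappa_{\zb}u+4(|\kappa|^2u)_{\zb}=0,
\]
and that of $X_{\zb}$ vanishes by conjugation. This defines $\cL$.

Write $\tilde u=\ell u+2VuX$. Then $\s{\tilde u}X=-u$ and $\s{\tilde u_z}{Y_z}=-2\kappa Vu$. Pairing \eqref{defL} with $\tilde v$ and integrating by parts gives
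\begin{equation}\label{uLu}
\int v\,\cL u=\int\s{L_W\tilde u}{\tilde v}-4\int V^2uv ,
\end{equation}
which is symmetric.

Now let $\Phi_t$ be the variation, $Y_t$ its conformal Gauss map, and $|dz+\mu_td\zb|^2$ its conformal structure. The map $Y_t$ is weakly conformal for this structure, and $W(\Phi_t)$ is its Dirichlet energy:
\[
W(\Phi_t)=2\int\frac{(1+|\mu_t|^2)\s{\partial_zY_t}{\partial_{\zb}Y_t}-2\Re\big(\mu_t\s{\partial_zY_t}{\partial_zY_t}\big)}{1-|\mu_t|^2}.
\]
Since $\dot X\equiv uY$ modulo $X$, we have $\dot\mu=-2\kb u$. Differentiating $\s YX=\s Y{X_z}=0$ shows that $\dot Y\equiv\ell u$ modulo $X$. Conformality gives $\s{\dot Y_z}{Y_z}=V\overline{\dot\mu}$, and so $\dot Y=\tilde u$. The pair $(Y,0)$ is critical for the Dirichlet energy with respect to both the map and the conformal structure. Hence only first derivatives enter, and
\[
\frac{d^2}{dt^2}W(\Phi_t)\Big|_{t=0}=4\int\Big(\s{L_W\tilde u}{\tilde u}+2V|\dot\mu|^2-4\Re\big(\dot\mu\s{\tilde u_z}{Y_z}\big)\Big).
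\]
The last two terms add up to $-4V^2u^2$, and \eqref{uLu} concludes the proof.
\end{proof}

\subsection{Multipliers}

Every character $k:\Gamma\to\C^*$ has the form $\gamma\mapsto e^{a\gamma+b\bar\gamma}$. We write $k=(a,b)$ and use additive notation. The character group is
\[
\C^2/\{(a,-\bar a):a\in\Lambda\},\qquad \Lambda=\{a\in\C: a\gamma-\bar a\bar\gamma\in2\pi i\Z\text{ for all }\gamma\in\Gamma\}.
\]
The function $y=a+\bar b$ is well defined and proper on this group, and $k$ is unitary exactly when $y=0$. Let $C^\infty_k$ denote the smooth functions, or sections, on $\C$ with multiplier $k$. By Fourier series, $\partial_z$ is invertible on $C_k^\infty$ if $a\notin\Lambda$, and $\partial_{\zb}$ is invertible if $\bar b\notin\Lambda$. Both conditions hold when $k\ne0$ is unitary. The numbers $N_W(k)$ and $N_S(k)$ are the indices of $\cL$ and $\cS$ on $C^\infty_k$.

If $a,\bar b\notin\Lambda$ and $u\in C_k^\infty$, put
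\[
w_k(u)=\ell u+2VuX+\partial_{\zb}^{-1}(2\kb u)\,Y_z+\partial_z^{-1}(2\kappa u)\,Y_{\zb}.
\]
We have $L_W(\varphi Y_z)=-(\varphi_{\zb}Y_z)_z$, together with the conjugate identity. So \eqref{defL} becomes
\begin{equation}\label{lift}
L_Ww_k(u)=-(\cL u)X,\qquad \s{w_k(u)}X=-u .
\end{equation}

\begin{lemma}\label{flag}
The holomorphic bundle $(E,\nabla_{\zb})$ is an iterated extension of trivial line bundles. Hence, on $E$ and on its exterior algebra, $\nabla_{\zb}$ is invertible on $C_k^\infty$ if $\bar b\notin\Lambda$, and $\nabla_z$ is invertible if $a\notin\Lambda$. The operator $\bar D$ is invertible on $C^\infty_k$ if $\bar b\notin\Lambda$.
\end{lemma}

\begin{proof}
The sections $Y_z$ and $X\wedge X_{\zb}$ are holomorphic and vanish nowhere. So the first two quotients of the holomorphic flag $\C Y_z\subset\operatorname{span}(X,X_{\zb})\subset Y_z^\perp\subset E$ are trivial, and the other two are their duals. The statement on $\nabla_z$ follows by conjugation. If $\bar D\beta=0$, then $\beta X_{\zb}-\beta_{\zb}X$ is holomorphic, so $\beta=0$. As $\bar D$ is elliptic of index zero, it is invertible.
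\end{proof}

\subsection{The Morse Index as a Relative Index}

Let $F_0,F_1$ be bounded Hermitian forms on a Hilbert space, given by invertible operators with compact difference. Let $\rel(F_1,F_0)$ be the opposite of the spectral flow of a path $F_t$ of compact perturbations of $F_0$ ending at $F_1$. It is the net number of eigenvalues that become negative. We use the following standard facts \cite{RS,FPR}.
\begin{enumerate}
\item[(R1)] It does not depend on the path. It is additive under concatenation and direct sums, and changes sign when both forms do.
\item[(R2)] If the path is $C^1$ and each crossing form $\dot F_t|_{\ker F_t}$ is non-degenerate, it is the opposite of the sum of their signatures.
\item[(R3)] Suppose that every $F_t$ restricts to an invertible form on a fixed closed subspace, and that the restriction $\hat F_t$ to the $F_t$-orthogonal complement has finite index. Then $\rel(F_1,F_0)=\operatorname{ind}\hat F_1-\operatorname{ind}\hat F_0$.
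\end{enumerate}

Fix a unitary $k\neq0$, and write sections of $E$ with multiplier $k$ as
\[
w=\ell u+\alpha X_z+\beta X_{\zb}+\varphi X .
\]
Let $\cH_k$ be the Hilbert space defined by $(u,\alpha,\beta,\varphi)\in W^{2,2}\times W^{1,2}\times W^{1,2}\times L^2$. Consider
\[
F(w)=\int\s{\nabla_{\zb}w}{\overline{\nabla_{\zb}w}},\qquad F_S(w)=\int\s{L_Sw}{\bar w},\qquad F_W(w)=\int\s{L_Ww}{\bar w}.
\]
An element of $\cH_k$ is of class $W^{1,2}$ modulo $X$. Therefore a form of order zero that vanishes on the line $\C X$ is compact. This applies to $F_S-F$ and $F_W-F$.

\begin{prop}\label{relative}
The form $F$ is bounded and invertible on $\cH_k$. If $\cL$ and $\cS$ are injective on $C_k^\infty$, then $F_W$ and $F_S$ are invertible, and
\[
\rel(F_W,F)=N_W(k),\qquad\rel(F_S,F)=N_S(k).
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The form $F$.} Put $\psi=\varphi+\beta_{\zb}$. By \eqref{frame} and \eqref{dl},
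\[
\nabla_{\zb}w=(\alpha_{\zb}-2\bar Du)X_z+\psi X_{\zb}+\tfrac\alpha2Z+\big(\psi_{\zb}-\bar D\beta-|\kappa|^2\alpha+2(\bar Du)_z-4\kb Bu\big)X .
\]
Integrating by parts and using $\int|\alpha_z|^2=\int|\alpha_{\zb}|^2$, we get
\begin{equation}\label{Fexplicit}
F(w)=\int2|\bar Du|^2+\tfrac12|\psi+\alpha_z|^2+\Re\Big(\bar\alpha\big(\bar D\beta+|\kappa|^2\alpha+4\kb Bu\big)\Big).
\end{equation}
Take $u$, $\alpha$, $\beta'=\beta+\bar D^{-1}(|\kappa|^2\alpha+4\kb Bu)$ and $\psi'=\psi+\alpha_z$ as coordinates on $\cH_k$. Then $F=\int2|\bar Du|^2+\frac12|\psi'|^2+\Re(\bar\alpha\bar D\beta')$. By Lemma~\ref{flag}, $F$ is invertible, and it is positive on the $F$-orthogonal complement of $\cH'=\{u=0\}$.

\textbf{Step 2: The form $F_W$.} On $\cH'$ we have $\s w{Y_{\zb}}=-\kb\beta$ and $\s w{\bar w}=\frac12(|\alpha|^2+|\beta|^2)$, so $F_W-F=-\int|\kappa\alpha|^2$ there. A term of this kind is absorbed by a change of $\beta$, as in Step~1. Hence $F+t(F_W-F)$ is invertible on $\cH'$ for all $t$. By \eqref{lift}, $w_k(u)$ is $F_W$-orthogonal to $\cH'$, and $F_W(w_k(u))=\int\bar u\,\cL u$. Now apply (R3).

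\textbf{Step 3: The form $F_S$.} Let $F_t=F-t\int|\s w{Y_z}|^2$, so that $F_1=F_S$. Let $w\in\ker F_t$, which is smooth by ellipticity, and put $v=\partial_z^{-1}\s w{Y_z}$. Then $\nabla_z(\nabla_{\zb}w+tvY_{\zb})=0$, so
\[
\nabla_{\zb}w=-tvY_{\zb},\qquad v_{z\zb}=\s{\nabla_{\zb}w}{Y_z}=-tVv .
\]
Conversely, if $v_{z\zb}=-tVv$, define $w$ by the first equation. Then $\s w{Y_z}-v_z$ is holomorphic, hence zero, and $w\in\ker F_t$. Thus $\ker F_t\cong\ker(\partial_z\partial_{\zb}+tV)$, and the crossing form $-\int|v_z|^2$ is negative definite. The dimensions of these kernels for $0<t<1$ add up to $N_S(k)$. Now apply (R2).
\end{proof}

\section{The Spectral Curve}

\subsection{Flat Connections on Spinors}

Let $\Sp=\C^4$ be a spinor module of $\R^{4,1}$, so that $vw+wv=2\s vw$ in $\End\Sp$. As $\mathrm{Spin}(4,1)=\mathrm{Sp}(1,1)$, it carries two structures:
\begin{itemize}
\item a Hermitian form $h$ of signature $(2,2)$ for which real vectors are skew-adjoint;
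\item an antilinear bijection $\mathsf j$ that commutes with real bivectors and satisfies $h(\mathsf j\psi,\mathsf j\psi)=h(\psi,\psi)$.
\end{itemize}
Set $\Theta=\frac12YY_z$, $\Theta'=\frac12YY_{\zb}$ and
\[
\nabla=d+\tfrac12Y\,dY,\qquad\nabla^\lambda=\nabla-\lambda^{-1}\Theta\,dz-\lambda\Theta'\,d\zb,\qquad\lambda\in\C^* .
\]
Then $\nabla Y=0$, and $\nabla$ induces the previous connection on $E\subset\End\Sp$. As a bundle with connection, $\End\Sp$ is the exterior algebra of $E$, so Lemma~\ref{flag} applies to it.

Since $\nabla_{\zb}\Theta=\nabla_z\Theta'=0$ and $\nabla^1=d$, every $\nabla^\lambda$ is flat. Moreover $Y\nabla^\lambda Y=\nabla^{-\lambda}$. The map $\mathsf j$ sends $\nabla^\lambda$-parallel sections to $\nabla^{1/\bar\lambda}$-parallel sections, and $h$ pairs these two spaces of sections perfectly.

The \emph{multipliers} of $\nabla^\lambda$ are the joint eigenvalues of its monodromy. We call $\lambda$ \emph{resonant} if there are fewer than four distinct ones.

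\begin{prop}\label{zero}
There are finitely many resonant values. Near $\lambda=0$, a gauge transformation that is holomorphic and invertible at $\lambda=0$ gives
\begin{equation}\label{const}
\nabla^\lambda=d-\lambda^{-1}\mathsf a(\lambda)\,dz-\mathsf b(\lambda)\,d\zb ,
\end{equation}
where $\mathsf a,\mathsf b$ are commuting matrices, holomorphic in $\lambda$ and independent of $z$. The four multipliers $(a_j,b_j)$ are meromorphic functions of $\zeta=\lambda^{1/2}$, with
\[
a_j=c_0\,i^j\zeta^{-1}+O(1),\quad c_0\neq0,\qquad b_j=O(1),\qquad \operatorname{Res}_{\lambda=0}\sum_ja_j\,db_j=-\frac W2 .
\]
\end{prop}

The behaviour at $\lambda=\infty$ follows by applying $\mathsf j$, which sends $(\lambda,a,b)$ to $(1/\bar\lambda,\bar b,\bar a)$.

\begin{proof}
\textbf{Step 1: The gauge.} The bundle $(\Sp,\nabla_{\zb})$ has degree zero, and its endomorphism bundle is an iterated extension of trivial line bundles. By Atiyah's classification \cite{Atiyah}, it is a line bundle of degree zero tensored with a sum of Atiyah's unipotent bundles. So in a suitable gauge $\nabla_{\zb}=\partial_{\zb}-\mathsf b_0$, where $\mathsf b_0$ is constant and has a single eigenvalue. Consider the equation
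\[
U_{\zb}-(\mathsf b_0+\lambda\Theta')U+U\mathsf b=0,\qquad\int U=\mathrm{Id},
\]
for a matrix function $U$ and a constant matrix $\mathsf b$. Its linearisation at $(\lambda,U,\mathsf b)=(0,\mathrm{Id},\mathsf b_0)$ is invertible, because $\ad\mathsf b_0$ is nilpotent. The implicit function theorem gives a solution that is holomorphic in $\lambda$ and smooth in $z$, with $\mathsf b'(0)=\int\Theta'$.

In the gauge $U$ we have \eqref{const}, with $\mathsf a$ a priori depending on $z$. Flatness reads $\mathsf a_{\zb}=[\mathsf b,\mathsf a]$. The eigenvalues of $\ad\mathsf b$ are small, so the non-constant Fourier modes of $\mathsf a$ vanish, and $[\mathsf b,\mathsf a]=0$. As $\mathsf a(0)=\Theta$, we have
\begin{equation}\label{traces}
\tr\mathsf a(0)=0,\qquad\tr\big(\mathsf a(0)\mathsf b'(0)\big)=\int\tr(\Theta\Theta')=-\int V=-\frac W2 .
\end{equation}

\textbf{Step 2: The order of the pole.} Let $\nu$ be the limit, as $m\to\infty$, of $1/m$ times the order of the pole in $\zeta$ of the operator $(\nabla_z^\lambda)^m$ on $\End\Sp$. It is unchanged by gauge transformations meromorphic in $\zeta$. By \eqref{const} and the Cayley--Hamilton theorem, $\nu$ is the largest order of a pole among the eigenvalues of $\lambda^{-1}\ad\mathsf a$, and it is zero if there is no pole.

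We compute $\nu$ in another frame. Let $Y_1=Y_z$, $Y_2=\nabla_zY_1$ and $Y_3=\nabla_zY_2$. These are independent, because $\s{Y_1}{Y_1}=\s{Y_1}{Y_2}=0$ and $\s{Y_2}{Y_2}=-\s{Y_1}{Y_3}=q$. Complete them locally to a frame of $E$ by $Y_4$, and set
\[
(e_0,\dots,e_4)=(\zeta Y,\ Y_1,\ \zeta Y_2,\ \zeta^2Y_3,\ \zeta^2Y_4).
\]
We have $\nabla_z^\lambda Y=\lambda^{-1}Y_1$, and $\nabla^\lambda_zw=\nabla_zw-\lambda^{-1}\s w{Y_1}Y$ for sections $w$ of $E$. So in this frame $\zeta\nabla_z^\lambda$ has coefficients holomorphic in $\zeta$. At $\zeta=0$ it reduces to an endomorphism with $e_0\mapsto e_1\mapsto e_2\mapsto e_3\mapsto qe_0$, which is not nilpotent. Since $\End\Sp=\C\oplus\C^5\oplus\Lambda^2\C^5$, we get $\nu=1$.

\textbf{Step 3: Conclusion.} By Step~2 and \eqref{traces}, some eigenvalue of $\lambda^{-1}\mathsf a$ has a Puiseux expansion starting with $c_0\zeta^{-1}$, where $c_0\neq0$. The multipliers at $\lambda$ and $-\lambda$ agree, and all $b_j$ are close to the eigenvalue of $\mathsf b_0$. So the sets $\{(a_j,b_j)\}\subset\C^2$ agree at $\lambda$ and $-\lambda$. Continuing the branch along successive half-turns produces the four leading coefficients $c_0i^j$. As these are distinct, $a_j$ and $b_j$ are meromorphic in $\zeta$. Also $\sum a_jdb_j=\lambda^{-1}\tr(\mathsf a\,d\mathsf b)$, so \eqref{traces} gives the residue.

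For $i\ne j$, the value of $y$ at $(a_i-a_j,b_i-b_j)$ tends to infinity as $\lambda\to0$. Hence small $\lambda$ are not resonant, and by symmetry neither are large ones. The resonant set is analytic in $\C^*$, so it is finite.
\end{proof}

The multipliers therefore define a compact Riemann surface $\cC$, possibly disconnected, with a branched covering $\lambda:\cC\to\C P^1$ of degree four. On $\cC^\circ=\lambda^{-1}(\C^*)$ we have a holomorphic multiplier map $k$. Over non-resonant values we choose locally a parallel section $\psi_p$ with multiplier $k(p)$, holomorphic in $p\in\cC^\circ$. We write $\psi_p^*$ for the dual basis.

\subsection{Jacobi Fields and Parallel Sections}\label{sec:jacobi}

For $\sigma\in\End\Sp$ and a parameter $\theta$, put
\[
P\sigma=\Theta\sigma-e^{-i\theta}\sigma\Theta,\qquad P'\sigma=\Theta'\sigma-e^{i\theta}\sigma\Theta' .
\]
The connection $\nabla^{\lambda,\theta}=\nabla-\lambda^{-1}P\,dz-\lambda P'\,d\zb$ is the tensor product of $\nabla^\lambda$ with the dual of $\nabla^{e^{i\theta}\lambda}$. Its flatness means that $[\nabla_{\zb},P]=[\nabla_z,P']=0$ and that
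\[
J_\theta:=-\nabla_z\nabla_{\zb}+P'P=-\nabla_{\zb}\nabla_z+PP' .
\]
For $w\in E$ we have $Pw=\s w{Y_z}Y$ when $\theta=0$, and $Pw=\frac12Y[Y_z,w]$ when $\theta=\pi$. Left multiplication by $Y$ turns $(P,P')$ at $\theta$ into $(-P,-P')$ at $\theta+\pi$. Using $[\Theta',Y]=-Y_{\zb}$ and $[[v,w],x]=4\s wxv-4\s vxw$, we find
\begin{equation}\label{ends}
\begin{gathered}
J_0(w_1+Yw_2)=L_Sw_1+YL_Ww_2,\qquad J_\pi(w_1+Yw_2)=L_Ww_1+YL_Sw_2,\\
J_0(uY)=(\cS u)Y,
\end{gathered}
\end{equation}
for sections $w_1,w_2$ of $E$ and functions $u$. This is the exchange of the two operators announced in the introduction.

Let $k=(a,b)$ with $\bar b\notin\Lambda$. On $C_k^\infty(\End\Sp)$ define
\[
R=\nabla_{\zb}^{-1}P',\qquad\cD=\nabla_z-PR .
\]
The two expressions for $J_\theta$ give $J_\theta=-\nabla_{\zb}\cD$ and $J_\theta R=-P'\cD$. Hence $\cD R=R\cD$, and $\ker J_\theta=\ker\cD$.

Consider a pair $(p,p')\in\cC^\circ\times\cC^\circ$ over non-resonant values. Near it we use coordinates $(t,\theta)$ defined by $\lambda(p)=e^t$ and $\lambda(p')=e^{t+i\theta}$. We denote by $a_t,b_t,a_\theta,b_\theta$ the partial derivatives of the components of $k(p)-k(p')$. The section $\sigma_{p,p'}=\psi_p\otimes\psi_{p'}^*$ is parallel for $\nabla^{\lambda(p),\theta}$, so $J_\theta\sigma_{p,p'}=0$. We call a pair \emph{simple} if it lies over non-resonant values and $b_t\neq0$. Let
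\[
\cP_\theta(k)=\{(p,p'):\lambda(p')=e^{i\theta}\lambda(p),\ k(p)-k(p')=k\}.
\]

\begin{lemma}\label{kernel}
Let $k=(a,b)$ with $\bar b\notin\Lambda$, and suppose that every pair in $\cP_\theta(k)$ is simple. Then for every $n\geq1$,
\[
\ker\cD^n=\cG_0\oplus\bigoplus_{(p,p')\in\cP_\theta(k)}\C\,\sigma_{p,p'},
\]
where $\cG_0=0$ if $a\notin\Lambda$, and $\dim\cG_0\leq256$ if $\theta=0$.
\end{lemma}

\begin{proof}
The space $\cG=\ker\cD^n$ is finite-dimensional and invariant under $R$. Let $\cG_0$ be the generalised kernel of $R$ in $\cG$. The equation $R\sigma=\lambda^{-1}\sigma$ means $\nabla^{\lambda,\theta}_{\zb}\sigma=0$, and in that case $\cD\sigma=\nabla_z^{\lambda,\theta}\sigma$.

\textbf{Step 1: Non-zero eigenvalues.} Let $\lambda^{-1}$ be an eigenvalue of $R$ on $\cG$. Some eigenvector is annihilated by $\cD$, hence parallel. So a pair of $\cP_\theta(k)$ lies over $(\lambda,e^{i\theta}\lambda)$, and both values are non-resonant. Expand any eigenvector in the frame of the sixteen sections $\sigma_{p,p'}$ over these values. Its coefficients are holomorphic functions with a multiplier, so they are multiples of exponentials. They are constant because $\cD$ is nilpotent. Thus the eigenspace is spanned by the corresponding $\sigma_{p,p'}$ with $(p,p')\in\cP_\theta(k)$.

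Suppose that $R\sigma_1=\lambda^{-1}\sigma_1+\sigma$ for such an eigenvector $\sigma\ne0$. Define $\lambda_\varepsilon$ by $\lambda_\varepsilon^{-1}=\lambda^{-1}+\varepsilon$. Then $\nabla_{\zb}^{\lambda_\varepsilon,\theta}(\sigma+\varepsilon\sigma_1)=O(\varepsilon^2)$. Expand $\sigma+\varepsilon\sigma_1$ in the frame at $\lambda_\varepsilon$, and take a coefficient that is non-zero at $\varepsilon=0$. Its $\varepsilon$-derivative is holomorphic. It is also a non-zero multiple of $a_tz+b_t\zb$ plus a periodic function. Integrating its $\zb$-derivative over $\Sigma$ gives $b_t=0$, which is excluded. So there is no Jordan block.

\textbf{Step 2: The eigenvalue zero.} On $\cG\cap\ker R$ the operator $\nabla_z=\cD$ is nilpotent. By Lemma~\ref{flag}, this space is zero if $a\notin\Lambda$, and has dimension at most $16$ in any case.

Let $\theta=0$, and let $\sigma_1,\dots,\sigma_m$ satisfy $R\sigma_i=\sigma_{i+1}$, $R\sigma_m=0$ and $\sigma_m\neq0$. Then $\sigma(\lambda)=\sum\lambda^{i-1}\sigma_i$ solves $\nabla_{\zb}^{\lambda,0}\sigma(\lambda)=\nabla_{\zb}\sigma_1$. Pass to the gauge with constant coefficients at $\lambda=\infty$. On each Fourier mode, $\nabla_{\zb}^{\lambda,0}$ acts as a $16\times16$ matrix with entries $O(\lambda)$. Four of its eigenvalues equal a non-zero constant, since $\bar b\notin\Lambda$. The other twelve tend to infinity by Proposition~\ref{zero}. Its inverse is therefore $O(\lambda^{15})$, and so $m\leq16$. Hence $\dim\cG_0\le16\cdot16$.
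\end{proof}

\section{Equality of the Averaged Indices}

\begin{proof}[Proof of Theorem~\ref{C}]
\textbf{Step 1: Generic characters.} The function $\lambda\,db/d\lambda$ is non-constant on each component of $\cC$, since it has poles over $\lambda=\infty$. So the pairs that are not simple, or that satisfy $\lambda(p')=\pm\lambda(p)$, form an analytic set of dimension at most one. Consider the image of this set under $(p,p')\mapsto k(p)-k(p')$, together with the critical values of this holomorphic map. It lies in a countable union of complex curves and points. The torus of unitary characters is totally real, so it meets this union in a null set.

Fix a unitary $k\neq0$ outside this null set. By Lemma~\ref{kernel}, $J_0$ is injective on $C^\infty_k$. By \eqref{lift} and \eqref{ends}, so are $\cL$ and $\cS$.

\textbf{Step 2: The path of forms.} Give $\End\Sp$ the Hermitian form $(\sigma,\tau)=\frac14\tr(\tau^\dagger\sigma)$, where $\dagger$ is the $h$-adjoint. For real $\theta$, the adjoint of $P$ is $-P'$. The \emph{odd} endomorphisms, those anticommuting with $Y$, are the $\sigma=w_1+Yw_2$ with $w_i\in E$. For them, $(\sigma,\sigma)=-\s{w_1}{\bar w_1}+\s{w_2}{\bar w_2}$. On $\cH_k\oplus\cH_k$ consider
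\[
G_\theta(\sigma)=\int(J_\theta\sigma,\sigma)=-F(w_1)+F(w_2)-\int(P\sigma,P\sigma),\qquad0\leq\theta\leq\pi .
\]
If $\sigma\in\operatorname{span}(X,YX)$, then $P\sigma$ is a left multiple of $X$, so $(P\sigma,P\sigma)=0$ because $X^2=0$. The last term is therefore compact. By \eqref{ends}, $G_0=(-F_S)\oplus F_W$ and $G_\pi=(-F_W)\oplus F_S$. Proposition~\ref{relative} and (R1) give
\begin{equation}\label{flow}
\rel(G_\pi,G_0)=2\big(N_S(k)-N_W(k)\big).
\end{equation}

\textbf{Step 3: The crossing forms.} We compute $\dot G(\sigma,\tau)=\int(\partial_\theta J_\theta\,\sigma,\tau)$ on all of $\ker J_\theta$, in the basis of Lemma~\ref{kernel}. Let $\sigma=\sigma_{p,p'}$ and $\lambda=\lambda(p)$. Let $\tau$ be a basis element that is parallel for $\nabla^{\mu,\theta}$. Then
\[
\partial_t\sigma=(a_tz+b_t\zb)\sigma+\sigma_1,\qquad\partial_\theta\sigma=(a_\theta z+b_\theta\zb)\sigma+\sigma_2,\qquad\sigma_1,\sigma_2\in C^\infty_k .
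\]
Differentiate $J_\theta\sigma=0$ in $\theta$ and pair with $\tau$. This gives
\[
\dot G(\sigma,\tau)=a_\theta\int(\nabla_{\zb}\sigma,\tau)+b_\theta\int(\nabla_z\sigma,\tau).
\]
The first integral equals $\lambda\int(P'\sigma,\tau)$. After integration by parts it also equals $\bar\mu^{-1}\int(P'\sigma,\tau)$. So it vanishes unless $\lambda\bar\mu=1$, and the same holds for the second integral.

Suppose that $\lambda\bar\mu=1$. Differentiating $\nabla^{\lambda,\theta}\sigma=0$ in $t$ gives
\[
\nabla_{\zb}\sigma=b_t\sigma+\nabla_{\zb}^{\lambda,\theta}\sigma_1,\qquad-\nabla_z\sigma=a_t\sigma+\nabla_z^{\lambda,\theta}\sigma_1 .
\]
The terms in $\sigma_1$ integrate to zero against $\tau$, and $(\sigma,\tau)$ is constant on $\Sigma$. Hence
\begin{equation}\label{crossing}
\dot G(\sigma,\tau)=(a_\theta b_t-b_\theta a_t)\,(\sigma,\tau).
\end{equation}
The Jacobian $a_\theta b_t-b_\theta a_t$ is non-zero by the choice of $k$.

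Let $p^*$ be the unique point over $1/\overline{\lambda(p)}$ with $h(\psi_p,\psi_{p^*})\neq0$. The involution $*$ preserves $\cP_\theta(k)$. By the above, $\dot G$ pairs $\sigma_{p,p'}$ non-trivially with $\sigma_{p^*,p'^*}$ and with no other basis element. So $\dot G$ is non-degenerate, and only the pairs fixed by $*$ contribute to its signature.

Call $p$ \emph{real} if $p=p^*$, that is, if $\lambda(p)=e^{i\phi}$ and $k(p)$ is unitary. Over the non-resonant part of the unit circle, the real points form open arcs parametrised by $\phi$. For a real point set
\[
\epsilon(p)=\sgn h(\psi_p,\psi_p),\qquad v(p)=\frac{da}{d\phi}(p).
\]
Along these arcs $b=-\bar a$. For a real pair, the Jacobian in \eqref{crossing} thus equals $2\Im(\overline{v(p)}v(p'))$, and $(\sigma,\sigma)$ has the sign $\epsilon(p)\epsilon(p')$.

It remains to restrict to odd sections. The involution $\sigma\mapsto Y\sigma Y$ preserves $\dot G$ and changes $\lambda$ into $-\lambda$. The sum of the eigenspaces with $\arg\lambda\in[0,\pi)$ is $\dot G$-orthogonal to its image under this involution, and the two span $\ker J_\theta$. Therefore $\dot G$ is non-degenerate on the odd part $\ker G_\theta$, and has half of its signature there. By (R2) and \eqref{flow},
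\begin{equation}\label{formula}
N_W(k)-N_S(k)=\frac14\sum\epsilon(p)\,\epsilon(p')\,\sgn\Im\big(\overline{v(p)}\,v(p')\big).
\end{equation}
The sum is over the real pairs with $k(p)-k(p')=k$ and $0<\phi'-\phi<\pi$.

\textbf{Step 4: Integration in $k$.} Identify the unitary characters with $\C/\Lambda$ through $a$. The Jacobian of $(\phi,\phi')\mapsto a(p)-a(p')$ has modulus $|\Im(\overline{v(p)}v(p'))|$. It is integrable, because $da$ is holomorphic near $\{|\lambda|=1\}$. By the area formula, the mean of \eqref{formula} is a constant multiple of
\[
\int_0^{2\pi}\!\!\int_\phi^{\phi+\pi}\Im\big(\overline{\mathbf v(\phi)}\,\mathbf v(\phi')\big)\,d\phi'\,d\phi,\qquad
\mathbf v(\phi)=\sum_{p\text{ real},\ \lambda(p)=e^{i\phi}}\epsilon(p)\,v(p).
\]
The map $\mathsf j$ permutes the real points over $e^{i\phi}$. It preserves $\epsilon$, and it replaces $k$ by $-k$, hence $v$ by $-v$. So $\mathbf v=0$, and the theorem follows.
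\end{proof}

\section{Estimates on the Spectral Curve}

From now on the conformal class lies in $K$, and $C$ denotes constants that depend only on $K$. Fix a reduced basis $\gamma_1,\gamma_2$ of $\Gamma$, and set
\[
\cE=\frac W{\sqrt{\log W}}>2 .
\]
The ordered pairs $(p,p')$ of distinct points of $\cC$ over the same non-resonant value form a covering of degree $12$. Let $\cX$ be its compactification, a compact Riemann surface that may be disconnected. On $\cX^\circ=\lambda^{-1}(\C^*)$ we write
\[
k=(a,b)=k(p)-k(p'),\qquad y=a+\bar b .
\]
By Proposition~\ref{zero}, $\cX$ has six points over $\lambda=0$. At each of them $a$ has a simple pole and $b$ is holomorphic. Over $\lambda=\infty$ the roles are reversed. So $y:\cX^\circ\to\C$ is harmonic and proper. Since
\[
\sum_{i,j}(a_i-a_j)\,d(b_i-b_j)=8\sum_ja_j\,db_j-2\Big(\sum_ja_j\Big)\Big(\sum_jdb_j\Big)
\]
and $\sum a_j$ is bounded, the residues of $a\,db$ over $\lambda=0$ add up to $-4W$.

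\subsection{Estimate of the Monodromy}

We use Rivi\`ere's $\varepsilon$-regularity theorem in the following form.

\begin{theorem}[\cite{Riviere}; see also {\cite[Section 3.2]{MR}}]\label{eps}
For every $M<\infty$ there are $\varepsilon_0>0$ and $C_M<\infty$ with the following property. If a conformal Willmore immersion of $B_r(x)$ satisfies $\|\nabla\omega\|_{L^{2,\infty}}\leq M$ and $\|e^\omega A\|^2_{L^2}\leq\varepsilon_0$, then
\[
r\,e^{\omega(x)}|A(x)|+r^2e^{\omega(x)}|\nabla H(x)|\leq C_M\|e^\omega A\|_{L^2(B_r(x))}.
\]
\end{theorem}

\begin{prop}\label{growth}
We have $|y|\leq CW$ on the part of $\cX$ where $W^{-1/4}\leq|\lambda|\leq W^{1/4}$.
\end{prop}

\begin{proof}
\textbf{Step 1: A good geodesic.} The measure $m=e^{2\omega}|A|^2dx$ has mass $4W$, and $|\Delta\omega|\,dx\leq m$. The Green function of $\Sigma$ therefore gives
\begin{equation}\label{green}
|\nabla\omega(x)|\leq C\int\frac{dm(x')}{\operatorname{dist}(x,x')} .
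\end{equation}
Let $\gamma\in\{\gamma_1,\gamma_2\}$. Push $m$ forward to the circle of closed geodesics of $\Sigma$ parallel to $\gamma$. By the Hardy--Littlewood inequality, there is such a geodesic $\mathfrak c$ whose $\rho$-neighbourhood has $m$-measure at most $CW\rho$ for all $\rho>0$. Consequently
\begin{equation}\label{good}
\sup_{x\in\mathfrak c}m(B_\rho(x))\leq CW\rho,\qquad\int_{\mathfrak c}m(B_\rho(x))\,|dx|\leq CW\rho^2,\qquad\int_{\mathfrak c}|\nabla\omega|\leq CW .
\end{equation}
For the last bound, integrate \eqref{green} along $\mathfrak c$. This gives $C\int(1+|\log\operatorname{dist}(x',\mathfrak c)|)\,dm(x')\le CW$.

Let $r=\delta/(W\log W)$ with $\delta$ small, and let $x\in\mathfrak c$. On $B_r(x)$, the contribution of $B_{2r}(x)$ to \eqref{green} has $L^{2,\infty}$ norm at most $CWr$. The remaining contribution is bounded pointwise by $CW\log(1/r)$. Hence $\|\nabla\omega\|_{L^{2,\infty}(B_r(x))}\leq C$, uniformly in $\delta$. Choose $\delta=\delta(K)$ so small that Theorem~\ref{eps} applies on $B_r(x)$. With \eqref{good} and the Cauchy--Schwarz inequality, we get
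\begin{equation}\label{online}
\int_{\mathfrak c}e^{2\omega}|A|^2\leq CW,\qquad\int_{\mathfrak c}e^\omega|\nabla H|\leq\frac{C\sqrt W}r\leq CW^{3/2}\log W .
\end{equation}

\textbf{Step 2: Parallel transport.} On $\C^5\subset\End\Sp$, with $(v\wedge v')w=\s w{v'}v-\s wvv'$, we have
\[
\nabla^{\lambda,0}=d+(1-\lambda^{-1})\,Y\wedge Y_z\,dz+(1-\lambda)\,Y\wedge Y_{\zb}\,d\zb .
\]
Use the periodic frame
\[
WX,\quad e^{-\omega}\partial_{x_1}\hat\Phi,\quad e^{-\omega}\partial_{x_2}\hat\Phi,\quad\hat n,\quad W^{-1}e^\omega(0,0,0,1,1),
\]
whose Gram matrix is constant. In this frame the connection matrix of $d$ is bounded by $C(W+|\nabla\omega|+e^\omega|A|)$. We have $Y=\hat n+W^{-1}e^\omega H\cdot WX$. Also, $dY$ is $W^{-1}e^\omega dH\cdot WX$ plus a combination of the second and third vectors with coefficients $O(e^\omega|A|)$. So the matrix of $Y\wedge dY$ is bounded by
\[
C\Big(e^\omega|A|+W^{-1}\big(e^\omega|\nabla H|+e^{2\omega}|A|^2\big)\Big).
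\]
By \eqref{good}, \eqref{online} and Gronwall's lemma, the logarithm of the norm of the monodromy along $\mathfrak c$, in either direction, is at most
\[
CW+C\big(|\lambda|+|\lambda|^{-1}\big)\sqrt W\log W\leq CW
\]
in the stated range. The same bound follows on $\End\Sp=\C\oplus\C^5\oplus\Lambda^2\C^5$. Each point of $\cX$ over $\lambda$ gives an eigenvalue of modulus $e^{\Re(y\gamma)}$ of this monodromy. Taking $\gamma=\gamma_1$ and $\gamma=\gamma_2$ proves the proposition.
\end{proof}

\subsection{Genus and Length Estimates}

For $i=1,2$, write $a\gamma_i+b\bar\gamma_i=y_i+\sqrt{-1}\,k_i$, with $y_i=\Re(y\gamma_i)$ and $k_i\in\R/2\pi\Z$. The functions $k_1,k_2$ are coordinates on the torus of unitary characters.

\begin{prop}\label{size}
The following hold on $\cX^\circ$.
\begin{enumerate}
\item[(1)] There are at most $C\cE$ points where $k=0$.
\item[(2)] Every non-trivial linear combination of $da$ and $db$ has at most $C\cE$ zeros, counted with multiplicity.
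\item[(3)] For $i=1,2$ and all but finitely many $\vartheta\in\R/2\pi\Z$, there are at most $C\cE$ points where $y=0$ and $k_i=\vartheta$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $|da|^2=\frac i2da\wedge d\bar a$. The Dirichlet density of $y$ is $2(|da|^2+|db|^2)$, and the pull-back by $y$ of the area form of $\C$ is $|da|^2-|db|^2$. Let $L=\frac14\log W$. A cut-off function that is affine in $\log|\lambda|$ on intervals of length $L/2$ has Dirichlet energy at most $C/L$ on $\cX$.

\textbf{Step 1.} Caccioppoli's inequality and Proposition~\ref{growth} give
\begin{equation}\label{cacc}
\int_{|\log|\lambda||\leq L/2}|\nabla y|^2\leq\frac{CW^2}L\leq C\cE^2 .
\end{equation}

\textbf{Step 2.} Let $\chi$ be the cut-off equal to $1$ for $|\lambda|\leq1$ and to $0$ for $\log|\lambda|\geq L/2$. We have $2i\,|db|^2=d\bar b\wedge db=d(y\,db)$. Apply Stokes' formula. The boundary terms over $\lambda=0$ converge to $\pm2\pi i$ times the residues of $a\,db$. Using \eqref{cacc}, we obtain
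\begin{equation}\label{db}
\int\chi\,|db|^2\leq CW+C\int|y|\,|d\chi\wedge db|\leq CW+CW L^{-1/2}\cE\leq C\cE^2 .
\end{equation}

\textbf{Step 3.} The form $\eta=\frac12\min(|y|,\cE)^2\,d\arg y$ on $\C$ has norm at most $\cE/2$. Its differential is the area form restricted to $\{|y|\leq\cE\}$. Each of the six poles over $\lambda=0$ contributes $\pi\cE^2$ in Stokes' formula, so
\[
\int_{|y|\leq\cE}\chi\,\big(|da|^2-|db|^2\big)\leq6\pi\cE^2+\int|d\chi\wedge y^*\eta|\leq C\cE^2 .
\]
Add twice \eqref{db}. The symmetry $\mathsf j$ preserves $y$ and exchanges the regions $|\lambda|<1$ and $|\lambda|>1$. Therefore
\begin{equation}\label{big}
\int_{|y|\leq\cE}|\nabla y|^2\leq C\cE^2 .
\end{equation}

\textbf{Step 4.} If $\Psi:\C\to\R$ is convex and Lipschitz, then $\Psi(y)$ is subharmonic. Test its Laplacian against $(1-|y|/\cE)_+$, which has compact support because $y$ is proper. By \eqref{big},
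\[
\int_{|y|\leq1}\Delta\big(\Psi(y)\big)\leq\frac{C\operatorname{Lip}\Psi}{\cE}\int_{|y|\leq\cE}|\nabla y|^2\leq C\,\cE\operatorname{Lip}\Psi .
\]
First take $\Psi=\sqrt{1+|y|^2}$. Then take $\Psi=|y_i|$, whose Laplacian is the measure $2|dk_i|$ on $\{y_i=0\}$. We get
\begin{equation}\label{small}
\int_{|y|\leq1}\big(|da|^2+|db|^2\big)\leq C\cE,\qquad\int_{\{y=0\}}|dk_i|\leq C\cE .
\end{equation}

\textbf{Step 5.} Choose $r_0=r_0(K)\le\frac12$ such that the ball of radius $r_0$ in $\C^2$ embeds in the character group. The map $k$ is proper and holomorphic. By Lelong's inequality, the area of its image in this ball, counted with multiplicity, is at least $\pi r_0^2\,\#k^{-1}(0)$. So \eqref{small} gives (1).

Over each resonant value lies a point with $k=0$, and $\lambda$ is unramified over the other points of $\C^*$. By (1), the total ramification of $\lambda:\cX\to\C P^1$ is at most $C\cE$. A non-trivial combination of $da$ and $db$ has a pole on each component of $\cX$, and at most twelve double poles in all. The Riemann--Hurwitz formula gives (2).

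Finally, remove from $\{y_i=0\}$ the zeros of $\gamma_ida+\bar\gamma_idb$. What remains is a union of smooth analytic arcs and circles on which $k_i$ is strictly monotone. The compact real-analytic set $\{y=0\}$ consists of finitely many points and of some of these arcs and circles. Each such arc ends at removed points, so by (2) there are at most $C\cE$ of them. An arc contains at most $1+\frac1{2\pi}\int|dk_i|$ solutions of $k_i=\vartheta$, and a circle contains exactly $\frac1{2\pi}\int|dk_i|$. Now (3) follows from \eqref{small}.
\end{proof}

\section{Proof of the Main Theorems for Non-Zero Quartic Form}

Let $\mathcal A$ be either $\cL$ or $\cS$, and let $N$ be the corresponding function $N_W$ or $N_S$. By \eqref{lift} and \eqref{ends},
\begin{equation}\label{intertwine}
J_0\big(Yw_k(u)\big)=-(\cL u)\,YX,\qquad J_0(uY)=(\cS u)\,Y .
\end{equation}
In both cases $u$ is recovered from the lifted section by a fixed bundle map.

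Only finitely many points of $\cX^\circ$ lie over resonant values or are zeros of $db$. So there is a countable set $\mathcal B\subset\C$, containing $\bar\Lambda$, with the following property. If $k=(a,b)$ and $b\notin\mathcal B$, then all pairs in $\cP_0(k)$ are simple, and they correspond to the points of $\cX^\circ$ with multiplier $k$.

\subsection{The Nullity}

\begin{prop}\label{nullity}
The kernel of $\mathcal A$ on $\Sigma$ has dimension $d\leq C\cE$.
\end{prop}

\begin{proof}
The operators $\mathcal A(a,b)=e^{-az-b\zb}\mathcal A\,e^{az+b\zb}$ on $\Sigma$ form a holomorphic family of Fredholm operators of index zero. Near the origin, the Lyapunov--Schmidt reduction replaces this family by a holomorphic $d\times d$ matrix that vanishes at the origin. Its determinant $\delta(a,b)$ vanishes there to order at least $d$.

Fix a small $b\notin\mathcal B$ and a small $a_0$. By the Smith normal form, the order of $\delta(\cdot,b)$ at $a_0$ is the dimension of the space of polar parts at $a_0$ of meromorphic germs $u(a)$ for which $\mathcal A(a,b)u(a)$ is holomorphic. The lifts in \eqref{intertwine} are meromorphic in $a$. They send such a germ to a germ whose image under the conjugated $J_0$ is holomorphic, and whose polar part determines that of $u$.

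After identifying $C^\infty_{(a,b)}$ with $C^\infty_{(a_0,b)}$, the operator $J_0$ becomes $-\nabla_{\zb}(\cD+a-a_0)$. A polar part $\sum_{i\ge1}\sigma_i(a-a_0)^{-i}$ with holomorphic image satisfies $\sigma_{i+1}=-\cD\sigma_i$. So it is determined by $\sigma_1\in\bigcup_n\ker\cD^n$. Lemma~\ref{kernel} yields
\begin{equation}\label{order}
\ord_{a_0}\delta(\cdot,b)\leq\#\{x\in\cX^\circ:k(x)=(a_0,b)\}+256\cdot\mathbf 1_{\{a_0=0\}} .
\end{equation}
In particular $\delta\not\equiv0$.

Write $\delta=a^{m_1}b^{m_2}\delta_1$, where $\delta_1$ is divisible by neither $a$ nor $b$. Then $d\leq m_1+m_2+\ord_0\delta_1(\cdot,0)$. Taking $a_0=0$ and $b$ generic in \eqref{order} gives $m_1\leq256$. As $\mathcal A$ is real, complex conjugation gives $m_2=m_1$.

As $b\to0$, exactly $m_1+\ord_0\delta_1(\cdot,0)$ zeros of $\delta(\cdot,b)$ tend to $0$. Since $k$ is proper, the points of $\cX^\circ$ counted in \eqref{order} for these zeros tend to $k^{-1}(0)$. Hence
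\[
m_1+\ord_0\delta_1(\cdot,0)\leq256+\sum_{k(x)=0}\big(1+\ord_xdb\big)\leq C\cE,
\]
by parts (1) and (2) of Proposition~\ref{size}.
\end{proof}

\subsection{The Index}

\begin{prop}\label{oscillation}
We have $\big|N(0)-\int N(k)\,dk\big|\leq C\cE$.
\end{prop}

\begin{proof}
A unitary character is determined by $b$. So, by Lemma~\ref{kernel} and \eqref{intertwine}, for all but countably many unitary $k$,
\[
\dim\ker\big(\mathcal A|_{C^\infty_k}\big)\leq\#\{x\in\cX^\circ:k(x)=k\}.
\]
By Proposition~\ref{size}(3), these dimensions add up to at most $C\cE$ along almost every circle $\{k_i=\vartheta\}$. The eigenvalues of $\mathcal A$ are continuous in $k$, so the oscillation of $N$ on such a circle is at most $C\cE$. Using one circle in each direction, we get $|N(k)-N(k')|\leq C\cE$ for almost every pair $(k,k')$. Thus $|N(k)-\int N|\le C\cE$ for almost every $k$.

For $k$ close to $0$ we have $N(0)\leq N(k)\leq N(0)+d$. Proposition~\ref{nullity} concludes the proof.
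\end{proof}

\begin{lemma}\label{korevaar}
There is a universal constant $c_1>0$ such that $\Ind_S\geq c_1W$.
\end{lemma}

\begin{proof}
By Korevaar's theorem \cite{Korevaar}, there is a universal $C_0$ such that the Laplace eigenvalues $0=\mu_0<\mu_1\le\cdots$ of any metric on a torus satisfy $\mu_j\cdot\mathrm{Area}\leq C_0\,j$. Apply this to $(4V+\varepsilon)|dz|^2$, whose area is at least $2W$, with $j=\lfloor W/C_0\rfloor$. We obtain a space of dimension $j+1$ on which $\int|\nabla u|^2\leq\frac12\int(4V+\varepsilon)u^2$. Letting $\varepsilon\to0$, we see that $-\Delta-2V$ has at least $j+1$ non-positive eigenvalues. Since $V>0$ almost everywhere, $4\cS=-\Delta-4V$ has at least $j+1$ negative eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}, and of Theorem~\ref{A} when $q\neq0$]
We have $N_W(0)=\Ind_W$ and $N_S(0)=\Ind_S$. Theorem~\ref{C} and Proposition~\ref{oscillation} give $|\Ind_W-\Ind_S|\leq C\cE$. Proposition~\ref{nullity} bounds the two nullities. With Lemma~\ref{korevaar}, this proves Theorem~\ref{B}, and
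\[
\Ind_W\geq c_1W-\frac{CW}{\sqrt{\log W}}\geq\frac{c_1}2W-C_K .\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem in the General Setting}\label{sec:general}

It remains to consider $q=0$. By Bryant's theorem \cite{Bryant}, after a M\"obius transformation we have $\Phi=\Psi/|\Psi|^2$. Here $\Psi:\Sigma\setminus\{z_1,\dots,z_m\}\to\R^3\setminus\{0\}$ is a complete minimal immersion with $m$ embedded planar ends, and $W=4\pi m$. We use Jacobi fields of $\Psi$ with logarithmic growth, as was done for spheres in \cite{HM,HKM}.

\begin{prop}\label{minimal}
In this case $\Ind_W(\Phi)\geq m-5$.
\end{prop}

\begin{proof}
\textbf{Step 1: Bounded Jacobi fields.} The potential $V$ is M\"obius invariant, so $4V$ is the energy density of the Gauss map of $\Psi$. Thus $(\log V)_{z\zb}=-V$ away from the branch points of this map, and $\cS$ is a multiple of the Jacobi operator of $\Psi$. Let
\[
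\mathcal N=\ker\cS\subset C^\infty(\Sigma,\R),\qquad\mathcal N_0=\{u\in\mathcal N:du(z_j)=0\text{ for all }j\}.
\]
We claim that $\dim\mathcal N_0\leq5$.

For $u\in\mathcal N$, the function $Q_u=u_{zz}-(\log V)_zu_z$ is holomorphic where $V\neq0$. At a branch point of order $r\geq1$ we have $(\log V)_z=r/z+O(1)$, so $Q_u$ has at most a simple pole. The Hopf differential $Q_\Psi$ of $\Psi$ has order $r$ at such a point if it is not an end, and order $r-2$ if it is. Every planar end is a branch point.

Let $u\in\mathcal N_0$. Near an end, $u_z=\alpha z+O(|z|^2)$, so $Q_u=(1-r)\alpha+O(|z|)$. It follows that $Q_\Psi Q_u$ is holomorphic on $\Sigma$, hence a complex constant. If this constant is zero, then $Q_u=0$, and $u$ is determined by its $1$-jet at one point. The claim follows.

\textbf{Step 2: Singular Jacobi fields.} Let $\mathcal V$ be the space of $\beta\in\R^m$ such that $\sum\beta_ju(z_j)=0$ for all $u\in\mathcal N_0$. Then $\dim\mathcal V\geq m-5$. For $\beta\in\mathcal V$, the functional $u\mapsto\sum\beta_ju(z_j)$ on $\mathcal N$ factors through $(du(z_j))_j$. So we can choose vectors $\xi_j$ and solve
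\[
(\Delta+4V)u_\beta=\sum_j\big(2\pi\beta_j\delta_{z_j}+\xi_j\cdot\nabla\delta_{z_j}\big),
\]
linearly in $\beta$. In a coordinate centred at $z_j$ we have $V=O(|z|^2)$. Hence $u_\beta$ is the sum of $\beta_j\log|z|+\Re(\alpha_j/z)$ and a $C^2$ function.

\textbf{Step 3: An isotropic subspace.} The normal variation $u_\beta$ of $\Psi$ corresponds to the normal variation $v_\beta=|\Phi|^2u_\beta$ of $\Phi$. Near $z_j$, the smooth function $|\Phi|^2$ equals $e^{2\omega(z_j)}|z|^2+O(|z|^3)$. So $v_\beta\in W^{2,2}(\Sigma)$ and $v_\beta(z_j)=0$. Moreover, $v_\beta$ has bounded second derivatives only if $\beta=0$.

Away from the ends, $u_\beta$ preserves the minimality of $\Psi$ to first order, so $v_\beta$ solves the linearised Willmore equation. The image of $v_\beta$ under the linearised operator is thus an element of $W^{-2,2}$ supported in $\{z_1,\dots,z_m\}$. It is therefore a combination of Dirac masses. Consequently $D^2W(v_\beta,v_{\beta'})=0$ for all $\beta,\beta'\in\mathcal V$.

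If $\dim\mathcal V>\Ind_W$, then some $v_\beta$ with $\beta\neq0$ is orthogonal to all negative eigenfunctions. Since $D^2W(v_\beta,v_\beta)=0$, it lies in the kernel, and so it is smooth. This contradicts $\beta\neq0$.
\end{proof}

Proposition~\ref{minimal} gives $\Ind_W\geq W/4\pi-5$ when $q=0$. Together with the previous section, this proves Theorem~\ref{A} with $c=\min\{c_1/2,1/4\pi\}$.

\end{document}
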